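\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Densely many first-order transitions]{Densely many first-order phase transitions in nearest-neighbour lattice models}
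\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the pressure of translation-invariant lattice models with finitely many spin values and nearest-neighbour interactions. As a function of the temperature it is traditionally expected to be piecewise analytic. We give a condition on a set of Wang tiles under which an associated model has a first-order transition in every interval of low temperatures, and we construct such tiles in every dimension $d\ge2$. In particular, the pressure of a finite-range model can fail to be analytic at every point of a half-line.
\end{abstract}
\maketitle

\section{Introduction}
Let $\mathcal S$ be a finite set of spin values. A \emph{nearest-neighbour model} on $\Z^d$ is given by functions $V_0:\mathcal S\to\R$ and $V_1,\dots,V_d:\mathcal S^2\to\R$. Its \emph{pressure} at inverse temperature $\beta>0$ is $P(\beta)=\lim_{L\to\infty}P_L(\beta)$, where
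\[
P_L(\beta)=L^{-d}\log\sum_{y\in\mathcal S^{(\Z/L)^d}}\exp\Big(-\beta\sum_z\Big[V_0(y(z))+\sum_{k=1}^dV_k(y(z),y(z+\ee_k))\Big]\Big).
\]
The convergence is locally uniform and $P$ is convex. We say that there is a \emph{first-order transition} at $\beta$ if $P$ is not differentiable there. Equivalently, two translation-invariant Gibbs states with different energy densities coexist at $\beta$, see \cite{Israel}.

In the traditional picture of phase transitions $P$ is analytic away from isolated points, see \cite[Ch.~5]{Ruelle69} and \cite{Ruelle77}. Pirogov--Sinai theory \cite{PS} supports this picture at low temperatures when there are finitely many periodic ground states and a Peierls condition holds. The picture fails for interactions of long range \cite{Israel,Sokal}. In particular, Kucherenko, Quas and Wolf \cite{KQW} prescribed infinite sequences of transitions, and Kucherenko and Quas \cite{KQ} realised essentially every convex function as a pressure. Both papers use continuous potentials of infinite range.

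Whether the picture is always correct for finite range is an old question. It is related to the search for a devil's staircase at positive temperature \cite{Bak}. The staircase of Bak and Bruinsma \cite{BB} requires infinite range and zero temperature. The infinite sequence of phases of the ANNNI model \cite{FS} comes from expansions around zero temperature, and the layering transitions of \cite{DM} occur in a model with infinitely many spin values. Tilings have been used to build finite-range models with irregular behaviour as $\beta\to\infty$ \cite{CH}, and models with non-periodic Gibbs states \cite{MT}. As far as we know, no model with finite range and finitely many spin values has been shown to have infinitely many first-order transitions in a compact interval of positive temperatures.

We answer the question in the negative, using an idea of Solomon \cite{Solomon} from the study of bounded displacement equivalence (see also \cite{SS}). He starts with two patches that have the same support and different tile counts. Substitution amplifies the difference by a subleading eigenvalue. One choice between the two patches at each of infinitely many scales then gives a family of tilings indexed by binary sequences, and the choices can be detected by counting tiles.

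We apply this mechanism with the non-real eigenvalue
\[\lambda=1+\ii\sqrt2 .\]
Roughly speaking, the choice at scale $k$ changes the free energy by a positive multiple of $\re(\lambda^k\zeta)$, where the argument of $\zeta\in\C$ moves with the temperature. The favoured choice is reversed when $\lambda^k\zeta$ crosses the imaginary axis, and the temperatures at which this happens for some $k$ are dense. The tile sets for which we can make this rigorous are called \emph{spiral systems}. They are defined in \S\ref{sec:background}, together with a nearest-neighbour model $\mathcal M(\tau,\eps)$. We prove the following.

\begin{thm}\label{thm:main}
Let $\tau$ be a spiral system in dimension $d\ge2$. For every sufficiently small $\eps>0$ there is $\beta_*$ such that the first-order transitions of $\mathcal M(\tau,\eps)$ are dense in $(\beta_*,\infty)$.
\end{thm}

\begin{cor}\label{cor:main}
For every $d\ge2$ there is a nearest-neighbour model on $\Z^d$, with finitely many spin values, whose first-order transitions are dense in a half-line $(\beta_*,\infty)$. Its pressure is analytic at no point of this half-line.
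\end{cor}

The restriction on $d$ is necessary, since for $d=1$ the pressure is analytic by the Perron--Frobenius theorem. A convex function with a dense set of corners is strictly convex. Hence in our model $\beta$ is a continuous monotone function of the energy density, and at low energies this function is locally constant on a dense open set. In this sense the caloric curve is a devil's staircase.

The number of spin values in our example is very large, and we do not expect this to be essential.

\begin{conj}
The conclusion of Corollary \ref{cor:main} holds for some finite-range pair interaction with two spin values.
\end{conj}

\begin{remark}
No fine tuning is involved. Fix a compact interval in $(\beta_*,\infty)$ and a range. The transitions remain dense in that interval when a sufficiently small function $g$ of the tiles, of that range, is added to the energy per site. To see this, take $\varphi_0^\beta=\beta g$ in place of $\varphi_0^\beta=0$ in \S\ref{sub:sum}.
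\end{remark}

Several tools are adapted from elsewhere. Self-simulating tiles, and the repair of errors by islands, follow G\'acs \cite{Gacs} and Durand, Romashchenko and Shen \cite{DRS}. The principle that stability requires pattern counts to be controlled by the number of defects is due to Mi\k{e}kisz \cite{Miekisz}. To remove unwanted eigenvalues we use masking, as in the cryptographic papers \cite{FKN,ISW}. Unstable phases are treated in the spirit of \cite{PS,GKK}, and the coupling in \S\ref{sub:sum} is a version of Dobrushin's comparison argument \cite{Dobrushin}. All the statements that we need are proved below.

\section{Background and definitions}\label{sec:background}
Fix $d\ge2$ and put $[n]=\{0,\dots,n-1\}$. Distances are measured in the supremum norm, and $B(z,r)$ is the closed ball in $\Z^d$. The shift is $(T^zy)(x)=y(z+x)$.

\subsection{Spiral systems}
A \emph{tile} is a unit cube with coloured faces. Tiles $t,t'$ \emph{match in direction $k$} if the face $+k$ of $t$ and the face $-k$ of $t'$ have the same colour. Given a finite tile set $\tau$, a \emph{patch} is a map from a subset of $\Z^d$ to $\tau$. It is \emph{valid} if adjacent tiles match. For a finite patch $x$, the vector $\vv(x)\in\Z^\tau$ counts the occurrences of each tile.

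For $y\in\tau^{\Z^d}$, let $h(y)$ be the number of $k$ for which $y(0),y(\ee_k)$ do not match in direction $k$. The \emph{defects} of $y$ are the points of $D(y)=\{z:h(T^zy)>0\}$.

\begin{definition}\label{def:spiral}
Let $m\ge1000$ be an integer and let $N\ge m^3$ be a multiple of $m^2$. A \emph{spiral system} is a finite non-empty tile set $\tau$, with a \emph{position} map $\pos:\tau\to(\Z/N)^d$, a \emph{label} map $c:\tau\to\Z/8$ and two substitutions $\varrho_0,\varrho_1:\tau\to\tau^{[N]^d}$, such that the following hold.
\begin{enumerate}
\item[(S1)] If $t,t'$ match in direction $k$, then $\pos(t')=\pos(t)+\ee_k$. The map $(a,t)\mapsto\varrho_a(t)$ is a bijection onto the valid patches on $[N]^d$ whose tile at $0$ has position $0$. The patches $\varrho_a(t),\varrho_{a'}(t')$ match in direction $k$ if and only if $a=a'$ and $t,t'$ match in direction $k$.
\item[(S2)] A valid patch on $\{-1,\dots,N\}^d$ whose tile at $0$ has position $0$ is determined by its restriction to $[N]^d$.
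\item[(S3)] Suppose that a patch on a box is valid outside a sub-box with sides at most $10$, whose distance from the complement of the box exceeds $2m$. Then it can be made valid by changing only tiles at distance less than $m$ from the sub-box.
\item[(S4)] The labels in $\varrho_a(t)$ are $c(t)$, $c(t)+1$, $c(t)+3$, $4a$, and $N^d-4$ further zeros.
\item[(S5)] The vector $\vv(\varrho_a\varrho_{a'}\varrho_{a''}(t))$ depends only on $a,a',a''$ and $c(t)$.
\end{enumerate}
\end{definition}

The spin values of the model $\mathcal M(\tau,\eps)$ are the tiles, with each tile of label $5$ taken in two copies. Adjacent tiles that do not match have energy $1$, each tile of label $4$ has energy $\eps$, and there are no other terms. Write $Sf(y)=\sum_{z\in[L]^d}f(T^zy)$. Summing over the copies gives
\begin{equation}\label{eq:model}
e^{L^dP_L(\beta)}=\sum_ye^{-\beta Sh(y)-Su^\beta(y)},\qquad
u^\beta(y)=\eps\beta\,\mathbf 1_{c(y(0))=4}-\log2\cdot\mathbf 1_{c(y(0))=5},
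\end{equation}
where $y$ runs over the $L\Z^d$-periodic elements of $\tau^{\Z^d}$.

\subsection{Supertiles}
For a binary word $w=w_0\dots w_{\ell-1}$ put $\varrho_w=\varrho_{w_0}\circ\dots\circ\varrho_{w_{\ell-1}}$. An occurrence of $\varrho_w(t)$ in a configuration is a \emph{supertile of level $\ell$}, with \emph{word} $w$ and \emph{top tile} $t$. It is \emph{good} if $\ell=0$, or if there is no defect within distance $3N^\ell$ of it. Sub-supertiles of good supertiles are good.

\begin{lem}\label{lem:recog}
If two supertiles in $y$ intersect, then one is a sub-supertile of the other. If $B(z,3N^\ell)$ contains no defect, then $z$ lies in the central supertile of an occurrence of $\varrho_w(x)$, where $|w|=\ell$ and $x$ is a valid patch on $\{-1,0,1\}^d$.
\end{lem}

\begin{proof}
For the first claim it suffices to show that intersecting supertiles of the same level $\ell$ coincide. By induction they share a sub-supertile of level $\ell-1$. By (S1) its top tile is well defined, and the position of that tile locates both supertiles.

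Suppose that $y$ is valid on $B(z,N(r+1))$. The positions define a grid of cubes of side $N$ there. By (S1), the $(2r+1)^d$ grid cubes around $z$ carry $\varrho_a(y')$, for some $a$ and some $y'$ that is valid on a ball of radius $r$. Apply this with $r=3N^i-2$ for $i=\ell-1,\dots,0$.
\end{proof}

It follows that $z$ lies in a good supertile of level $\ell$ whenever $B(z,4N^\ell)$ contains no defect. It also follows that adjacent good supertiles of a common positive level are aligned, have the same word, and have matching top tiles.

\begin{lem}\label{lem:fill}
Suppose that $D(y)\cap B(z,3mN^j)\subset B(z,4N^j)$. Then there is $y'$, equal to $y$ outside $B(z,2mN^j)$, with $D(y')=D(y)\setminus B(z,4N^j)$.
\end{lem}

\begin{proof}
We claim that for each $i\le j$ there is a grid of cubes of side $N^i$ with the following property. The grid cubes that lie in $B(z,3mN^j)$ and miss $B(z,4N^j)$ carry $\varrho_w(x)$, for some word $w$ of length $i$ and some valid patch $x$.

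This is clear for $i=0$. If it holds for $i$, then $x$ is defined on a box with a sub-box removed, and the margin is at least $3m-6$ tiles wide. This region is connected because $d\ge2$. So the positions in $x$ define a single coarser grid, and for $i<j$ property (S1) gives the claim for $i+1$.

For $i=j$ the sub-box has sides at most $10$. Repair $x$ by (S3) and apply $\varrho_w$.
\end{proof}

We fix a choice of $y'$ that is covariant under translations and in which the new tiles depend only on $y|_{B(z,3mN^j)}$. We call it the \emph{filling of $y$ at $z$} at level $j$.

\section{Proof of Corollary \ref{cor:main}}\label{sec:example}
In view of Theorem \ref{thm:main}, it is enough to construct a spiral system. The patch $\varrho_a(t)$ will be an array of blocks, which runs a circuit checking that $t$ is a tile. The data are masked, so that tile counts reveal only what (S4) requires. Notation introduced in this section is not used outside it.

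\subsection{Cells}
Put $A=\{0,1\}^{3d}$, $V=A^{d+4}$ and $\mathcal K=\{-2,\dots,2\}^d$. Faces are indexed by $\phi\in\{\pm1,\dots,\pm d\}$. A \emph{type} $\gamma$ consists of
\begin{itemize}
\item an index $i\in\{1,\dots,b\}$ and a set $Z\subset V\times\mathcal K\times\{0,1\}$;
\item a set of faces, called \emph{outer}, and maps $f_\phi:V\to V$;
\item a map $\ell:V\times\{0,1\}\to\Z/8$.
\end{itemize}
The type is \emph{closed} if $\ell\equiv0$, and \emph{open} otherwise. The number of types is $b$ times a constant depending on $d$. So we can fix $b$ and encode the set $\Gamma$ of types injectively by binary strings $(\gamma[1],\dots,\gamma[b])$.

A \emph{state} is a tuple $s=(v,\kappa,\gamma',a)\in V\times\mathcal K\times\Gamma\times\{0,1\}$. It is \emph{marked} if, for every $k\le d$, the $k$th bit of the $k$th entry of $v$ is $1$. It is \emph{allowed for $\gamma$} if $(v,\kappa,\gamma'[i])\in Z$ and, in case it is marked, $\gamma'=\gamma$. Its \emph{colour} $c^\gamma_\phi(s)$ is $(f_\phi(v),a)$ on outer faces and $(f_\phi(v),\kappa,\gamma',a)$ on the other faces.

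A \emph{layout} is a map $\LL:[n]^d\to\Gamma$, and the points of $[n]^d$ are its \emph{cells}. A \emph{solution} assigns to each cell $x$ a state allowed for $\LL(x)$, so that colours agree across all faces inside $[n]^d$.

\subsection{Tiles}
Identify the set of states, and also the set of colours, with subsets of $\Z/M$, where $M\ge1000$. Put $G=(\Z/M)^2$, $Q=|G|\cdot|G|!$ and $m=Q^2+4$. None of these depends on the layout.

The \emph{class} $\kappa(q)\in\mathcal K$ of $q\in[m]^d$ has $k$th coordinate $-2,-1,1,2$ when $q_k=0,1,m-2,m-1$ respectively, and $0$ otherwise. Let
\[\iota(q)=\sum_{k:\ \kappa_k(q)=0}(q_k-1)\in\Z/Q.\]
Fix a bijection $\Z/Q\to G\times\operatorname{Sym}(G)$ under which the first coordinate of the $G$-component of $\iota$ is $\iota\bmod M$. The image $(r_q,\pi_q)$ of $\iota(q)$ is the \emph{key} of $q$.

Let $s$ be allowed for $\gamma$. Its \emph{secret} in the class $\kappa$ is the following element of $G$:
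\[(s,0)\ \text{ if }\kappa=0,\qquad(s,c^\gamma_{\pm k}(s))\ \text{ if }\kappa=\pm\ee_k,\qquad(0,c^\gamma_{\pm k}(s))\ \text{ if }\kappa=\pm2\ee_k.\]
Let $R(\gamma,\kappa)$ be the set of secrets that arise in this way. The remaining classes are \emph{idle}. For them the secret is $0$ and $R(\gamma,\kappa)=\{0\}$.

Given a layout, put $N=mn$ and
\[\tau=\{(p,q,\sigma):p\in[n]^d,\ q\in[m]^d,\ \sigma\in R(\LL(p),\kappa(q))\},\qquad\pos(p,q,\sigma)=mp+q.\]
This set is non-empty because there are idle classes. The label of a tile is $0$ unless $q=(2,\dots,2)$. In that case $\sigma=((v,\kappa,\gamma',a),0)$, and the label is $\ell(v,a)$, with $\ell$ taken from $\LL(p)$.

The face $-k$ of a tile has colour $(\pos,\chi_{-k})$ and the face $+k$ has colour $(\pos+\ee_k,\chi_{+k})$. The symbols $\chi_\phi$ depend only on the class and on the \emph{masked secret} $\hat\sigma=\sigma+r_q$:
\[
\begin{array}{lll}
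\kappa=0:&\chi_{+k}=\hat\sigma_1,&\chi_{-k}=\hat\sigma_1-1\quad\text{for all }k;\\
\kappa=\pm\ee_k:&\chi_{\mp k}=\hat\sigma_1,&\chi_{\pm k}=\hat\sigma_2;\\
\kappa=\pm2\ee_k:&\chi_{+k}=\hat\sigma_2,&\chi_{-k}=\hat\sigma_2.
\end{array}
\]
All other symbols are $0$. For $s$ allowed for $\LL(p)$, the \emph{block} $(p,s)$ is the patch on $[m]^d$ whose tile at $q$ is $(p,q,\sigma)$, where $\sigma$ is the secret of $s$ in the class $\kappa(q)$. The tiles of class $0$ form its \emph{core}.

\begin{lem}\label{lem:blocks}
The blocks are exactly the valid patches on $[m]^d$ whose tile at $0$ has $q=0$. Blocks $(p,s)$ and $(p+\ee_k\bmod n,s')$ match in direction $k$ if and only if the colour of $s$ on the face $+k$ equals that of $s'$ on the face $-k$. Moreover, (S2) and (S3) hold.
\end{lem}

\begin{proof}
Consider a line of tiles in direction $k$ with consecutive positions. If $\kappa_{k'}\ne0$ on this line for some $k'\ne k$, then all its symbols $\chi_{\pm k}$ vanish and impose nothing.

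Otherwise the line passes through cores. A step that ends in a core increases $\iota$ by $1$, and the other steps preserve $\iota$, since $Q^2\equiv0$. So the masks cancel in every matching condition. Between two tiles of which at least one is in a core, matching says that the first coordinates of the secrets agree. Among the four tiles that separate two cores, it says that the second coordinates agree. This proves the first two claims.

In (S2), each tile outside $[N]^d$ is either idle, and so determined by its position, or has class $\pm2\ee_k$. In the second case it is determined by the colour of the face that it shares with $[N]^d$.

In (S3), the positions outside the sub-box define a grid of cubes of side $m$. The grid cubes that meet the sub-box, and their neighbours, lie in the box. In each of them the part of the core outside the sub-box is non-empty and connected, so it determines an allowed state. Adjacent cores are joined by $Q^{2(d-1)}>10^{d-1}$ parallel segments of six tiles. One of these misses the sub-box, so the two states have equal colours on the common face. Now replace each grid cube that meets the sub-box by the corresponding block.
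\end{proof}

\subsection{The layout}

\begin{lem}\label{lem:layout}
There is a layout, with $n\ge m^2$ a multiple of $m$, whose solutions $(s_x(a,t))_x$ are indexed bijectively by $(a,t)\in\{0,1\}\times\tau$ and have the following properties.
\begin{enumerate}
\item The colours of the solution $(a,t)$ on the side $+k$ of $[n]^d$ equal those of the solution $(a',t')$ on the side $-k$ if and only if $a=a'$ and $t,t'$ match in direction $k$.
\item Exactly four cells have an open type. Their states depend only on $a$, $\pos(t)$ and $c(t)$. The values of $\ell$ on these states are $c(t)$, $c(t)+1$, $c(t)+3$ and $4a$.
\item Fix $x,a,\kappa$ and a cell $p$ of closed type, and let $q$ be uniformly distributed in the class $\kappa$. Then the law of $s_x(a,(p,q,\sigma))$ is the same for all $\sigma\in R(\LL(p),\kappa)$.
\end{enumerate}
\end{lem}

\begin{proof}
We describe the layout by \emph{registers}. A register is a variable with values in $A$, supported on a connected set of cells. The entries of $v$ at a cell hold the registers supported there, and unused entries are $0$. The outer faces are those on the boundary of $[n]^d$, and there $f_\phi$ \emph{displays} certain bits, specified below. On the other faces $f_\phi$ lists the registers common to the two cells.

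A solution then gives one value to each register, and global values to $\kappa,\gamma',a$. Through the set $Z$, a cell can impose any constraint on its registers, on $\kappa$ and on one bit of $\gamma'$.

\emph{The pointer.} For $i\in[n]$, the $i$th pointer register is supported on the cells that have a coordinate equal to $i$. Any two of these supports meet. The $k$th entry of $v$ at the cell $x$ is the pointer register $x_k$, and repeated entries are constrained to be equal. The register $i$ holds bits $\alpha_{k,i},\alpha'_{k,i},\alpha''_{k,i}$ for $1\le k\le d$, with the $\alpha_{k,i}$ first. We impose the integer equations
\[\alpha''_{k,0}=\alpha_{k,0},\qquad\alpha''_{k,i}=\alpha''_{k,i-1}+\alpha_{k,i}\quad(i\ge1),\qquad\alpha''_{k,n-1}=1.\]
They say that $\alpha_{k,i}=\mathbf 1_{p_k=i}$ for some $p\in[n]^d$. The cell $p$ is then the only cell with a marked state, and so $\gamma'=\LL(p)$. We also require $\alpha'_{k,i}=\alpha_{k,i-1\bmod n}$ if $\kappa_k=2$, and $\alpha'_{k,i}=\alpha_{k,i}$ otherwise.

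\emph{Three circuits.} For each $k$ with $\kappa_k(q)=0$ write $q_k-2=\xi+Q\xi'$, where $\xi,\xi'\in[Q]$. The \emph{code} of $q$ lists, in binary and in fields of fixed length, the class $\kappa(q)$ and the digits $\xi'$ and $\xi+\xi'\bmod Q$ of these coordinates. It determines $q$. If $q$ is uniform in a class that is not idle, then each of the two digits is independent of $\xi$. Hence
\begin{equation}\label{eq:key}
\text{given any one bit of the code, the key is uniform on }G\times\operatorname{Sym}(G).
\end{equation}
Fix three Boolean circuits with the following tasks. Each may read $\kappa$ and $\gamma'$.
\begin{enumerate}
\item[(I)] The inputs are $\hat\sigma\in G$ and $\pi\in\operatorname{Sym}(G)$. The circuit computes $\pi(\hat\sigma)$, the symbols $\chi_\phi$, and an element $o$, which is $\hat\sigma$ if $\gamma'$ is open and $0$ otherwise.
\item[(II)] The inputs are an element of $G$ and a set $E\subset G$. The circuit checks that the element belongs to $E$.
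\item[(III)] The inputs are $q\in[m]^d$ and $o\in G$. The circuit checks that $\kappa(q)=\kappa$. It computes the codes of $q$ and of each $q+\ee_k\bmod m$, the permutation $\pi_q$, and the set $E=\pi_q(R(\gamma',\kappa)+r_q)$. It also computes a value $c$. This is $0$ if $\gamma'$ is closed. Otherwise it is the label belonging to $\gamma'$, $q$ and the secret $o-r_q$, or $0$ if no such label is defined.
\end{enumerate}
Each circuit rejects bit strings that do not encode inputs. We connect the circuits as follows: (III) supplies $\pi$ to (I) and $E$ to (II), while (I) supplies $\pi(\hat\sigma)$ to (II) and $o$ to (III). All gate values are then determined by $\kappa,\gamma',q,\hat\sigma$. The checks succeed exactly when $\kappa=\kappa(q)$ and $\hat\sigma-r_q\in R(\gamma',\kappa)$.

\emph{Placing the circuits.} The circuits do not depend on $n$ or on $\LL$. So we can take a large multiple $n\ge m^2$ of $m$ and split $[n]$ into long intervals $I_1<I_2<I_3$, one for each circuit. Let $K_i$ be the union of the $d$ axis-parallel lines through the cell $(i,i,0,\dots,0)$. Each index $i\in I_\nu$ has a \emph{long} register supported on $K_i$, and a \emph{short} register supported on $\{x\in K_i:x_1,x_2\in I_\nu\}$.

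A cell $x$ carries such registers only for the indices $x_1$ and $x_2$, so $d+4$ entries suffice. Two long registers $i,i'$ meet at $(i,i',0,\dots,0)$. So do two short registers from the same interval.

Store each gate, with its input and output bits, in a short register of the appropriate interval. To pass a bit between circuits, copy it to a long register at each end and equate the two long registers. Three further short registers in $I_3$ hold $c$, $c+1$ and $c+3$. At their cells $(i,i,0,\dots,0)$ let $\ell$ read this value. At the corresponding cell of one unused index let $\ell=4a$. All other types are closed, and all unused bits are $0$.

\emph{Displays.} In direction $k$, bits are displayed at the two ends of the line of $K_i$ in that direction.
\begin{itemize}
\item For every $i$, the lower end displays $\alpha_{1,i},\dots,\alpha_{d,i}$. The upper end displays the same list with $\alpha'_{k,i}$ in place of $\alpha_{k,i}$.
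\item For each bit of a symbol we reserve an index in $I_1$. Both its registers hold that bit of $\chi_{-k}$ and that bit of $\chi_{+k}$. The first is displayed at the lower end and the second at the upper end.
\item For each bit of a code we reserve an index in $I_3$. Its short register holds that bit for $q$ and for $q+\ee_k$. Its long register copies only the first, which is displayed at the lower end. The second is displayed at the upper end. This end lies in the support of the short register, because $I_3$ is the last interval.
\end{itemize}

The solutions now correspond bijectively to the pairs $(a,t)$ with $t=(p,q,\hat\sigma-r_q)\in\tau$. The displays on the sides $\pm k$ encode, in the same format, the colours of the faces $\pm k$ of $t$. This gives (1). The four open cells carry only pointer registers, global values and the stated values of $\ell$, which gives (2).

For (3) we may assume that $\kappa$ is not idle. The global values and the pointer are fixed, and $o=0$. We claim that none of the following has a law that depends on $\sigma$:
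\begin{enumerate}
\item[(i)] $(q,\pi_q,E)$;
\item[(ii)] $(\hat\sigma,\pi_q)$, together with any one bit of the code of $q$;
\item[(iii)] $(\hat\sigma,\pi_q(\hat\sigma),E)$.
\end{enumerate}
This is trivial for (i), and for (ii) it follows from \eqref{eq:key}. In (iii), $\hat\sigma$ is uniform. Given $\hat\sigma$, the pair $(\pi_q(\hat\sigma),E)$ is uniform among the pairs formed by an element and a set of size $|R(\LL(p),\kappa)|$ that contains it.

If $x_1,x_2$ lie in the same interval, the short and long registers at $x$ belong to one circuit. They are then functions of one of (i)--(iii). Otherwise $x$ carries no short register and at most two long ones. Each long register is one bit of the code of $q$, or a function of one of $\pi_q$, $E$, $\hat\sigma$, $\pi_q(\hat\sigma)$. Any two such values are jointly a function of one of (i)--(iii). This proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
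Use the layout of Lemma \ref{lem:layout}, and let $\varrho_a(t)$ be the array of blocks $(x,s_x(a,t))$, $x\in[n]^d$. Lemma \ref{lem:blocks} and parts (1) and (2) of Lemma \ref{lem:layout} give (S1)--(S4).

Consider a block of closed type in $\varrho_{a'}(t)$. Its tiles of a given class have a common secret. By part (3), the sum of $\vv(\varrho_a(t'))$ over these tiles $t'$ does not depend on that secret. The blocks of open type depend only on $a'$, $\pos(t)$ and $c(t)$. Hence $\vv(\varrho_a\varrho_{a'}(t))$ depends only on $a$, $a'$, $\pos(t)$ and $c(t)$.

The position and label of each tile of $\varrho_{a''}(t)$ are determined by $a''$ and $c(t)$, so (S5) follows. Thus $\tau$ is a spiral system and Theorem \ref{thm:main} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Throughout this section $\tau$ is a spiral system. The letter $C$ and the symbol $O(\cdot)$ refer to constants that depend only on this system. We take $\eps$ small in terms of these constants, and then $b$ large in terms of them and of $\eps$. We work with $\beta\in[b,b+2]$ and show that every neighbourhood of $b+1$ contains a first-order transition.

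\subsection{Averages over supertiles}
For $f:\tau^{\Z^d}\to\R$, let $\var_rf$ be the supremum of $|f(y)-f(y')|$ over pairs that agree on $B(0,r)$. Put
\[\norm f=\sup|f|+\sum_{i\ge0}N^{id}\var_{N^i}f.\]
Let $\Omega$ be the space of binary sequences $\omega=\omega_0\omega_1\cdots$. For a function on $\Omega$, let $\Delta_k$ denote its value with $\omega_k$ set to $1$ minus its value with $\omega_k$ set to $0$. Finally put
\[\varsigma=\frac{\log2}{\sqrt2},\qquad\zeta(\beta)=\eps\beta+\ii\varsigma.\]

\begin{lem}\label{lem:averages}
On the functions with $\norm f<\infty$ there are linear functionals $\mu_\omega(f)\in\R$ and $\zeta_\omega(f)\in\C$, both $O(\norm f)$, with $\mu_\omega(f)$ continuous in $\omega$, such that the following hold.
\begin{enumerate}
\item If $\Sigma$ is a good supertile of level $\ell$ in $y$ whose word is a prefix of $\omega$, then
\[\sum_{z\in\Sigma}f(T^zy)=N^{\ell d}\mu_\omega(f)+O(|\lambda|^\ell\norm f).\]
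\item If $\omega$ and $\omega'$ have the same first $k$ letters, then
\[\Delta_k\mu_{\omega'}(f)=N^{-(k+1)d}\big(\re(\lambda^k\zeta_\omega(f))+O(\norm f)\big).\]
\item $\Delta_k\mu_\omega(u^\beta)=N^{-(k+1)d}\re(\lambda^k\zeta(\beta))$.
\end{enumerate}
\end{lem}

\begin{proof}
Freeze the tiles outside $B(0,N^i)$ and take successive differences. This gives a linear decomposition $f=\sum_if_i$, where $f_i$ depends only on $B(0,N^i)$ and $\sum_iN^{id}\sup|f_i|\le C\norm f$. So it suffices to treat a function $f$ that depends only on $B(0,N^i)$, with $N^{id}\sup|f|$ in place of $\norm f$.

By Lemma \ref{lem:recog} and (S2), the sum of $f$ over a good supertile of level $i+1$ depends only on its word and its top tile. Put $n=i+4$. By (S5), the sum over a good supertile of level $n$, with word $\omega_0\dots\omega_{n-1}$ and top tile $t$, has the form $A(c(t))$, where $|A|\le N^{nd}\sup|f|$. Write $A=\bar A+A^\circ$, with $\bar A$ constant and $A^\circ$ of mean zero on $\Z/8$.

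Record the labels of a patch by the element $\sum X^{c(t)}$ of $\R[X]/(X^8-1)$, and regard $A^\circ$ as a linear form on this ring. Put $\theta=1+X+X^3$. By (S4), applying $\varrho_a$ multiplies the record by $\theta$ and adds $X^{4a}+N^d-4$ for each tile of the patch. So for $\ell\ge n$ and top tile $t$, the sum in (1) equals
\begin{equation}\label{eq:exact}
N^{(\ell-n)d}\bar A+A^\circ(\theta^{\ell-n}X^{c(t)})+N^{\ell d}\sum_{k=n}^{\ell-1}N^{-(k+1)d}A^\circ\big(\theta^{k-n}(X^{4\omega_k}+N^d-4)\big).
\end{equation}
At the eighth roots of unity other than $1$, the values of $\theta$ are $\pm1$, $\lambda$ and $\bar\lambda$. Hence $A^\circ(\theta^kX^c)=O(|\lambda|^k\sup|A|)$. Define
\[\mu_\omega(f)=N^{-nd}\bar A+\sum_{k\ge n}N^{-(k+1)d}A^\circ\big(\theta^{k-n}(X^{4\omega_k}+N^d-4)\big).\]
Then $\mu_\omega(f)=O(\sup|f|)$. Part (1) follows from \eqref{eq:exact} for $\ell\ge n$, and is trivial for $\ell<n$.

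For $k\ge n$ we have $\Delta_k\mu_\omega(f)=N^{-(k+1)d}A^\circ(\theta^{k-n}(X^4-1))$. Since
\[(\theta-1)^2(X^4-1)=-2(X^4-1),\]
the last factor satisfies a linear recurrence in $k$ with roots $\lambda,\bar\lambda$. It therefore equals $\re(\lambda^k\zeta_\omega(f))$, where $\zeta_\omega(f)=O(|\lambda|^{-n}\sup|A|)$ depends only on the first $n$ letters of $\omega$. This gives (2) for $k\ge n$. For $k<n$, both the left side of (2) and its main term are absorbed by the error term.

By (1), $\mu_\omega(f)$ is the limit of the averages of $f$ over good supertiles. For $f=u^\beta$, formula \eqref{eq:exact} also holds with $n=0$ and $A=\eps\beta\mathbf 1_{\{4\}}-\log2\cdot\mathbf 1_{\{5\}}$. The recurrence then starts with $\eps\beta$ and $\eps\beta-\log2$, which gives (3).
\end{proof}

\subsection{Crossings}
Put $\delta=e^{-b/30}$, $\vartheta_k=|\lambda|^kN^{-(k+1)d}$ and $\nu_k=(\lambda/|\lambda|)^k$. A \emph{free energy} on an interval $J\subset[b,b+2]$ is a function
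\[F(\beta,\omega)=\mu_\omega(u^\beta+\varphi^\beta),\]
where $\beta\mapsto\varphi^\beta$ is $C^1$ and $\norm{\varphi^\beta},\norm{\partial_\beta\varphi^\beta}\le\delta$. By Lemma \ref{lem:averages},
\begin{equation}\label{eq:Delta}
\Delta_kF=\vartheta_k\big(\re(\nu_k\zeta(\beta))+O(\delta)\big),\qquad
\partial_\beta\Delta_kF=\vartheta_k\big(\eps\re\nu_k+O(\delta)\big).
\end{equation}
We call $\beta$ a \emph{$K$-crossing} of $F$ if $F(\beta,\cdot)$ has two minimisers that differ among their first $K$ letters.

For each word of length $K$, the set of $\beta$ at which some minimiser begins with that word is closed. Hence, on an interval without $K$-crossings, all minimisers have the same first $K$ letters.

\begin{lem}\label{lem:crossings}
Let $F,\tilde F$ be free energies on a closed interval $J$ of positive length.
\begin{enumerate}
\item Suppose that $\omega$ minimises $F(\beta,\cdot)$, that $\omega'$ minimises $\tilde F(\beta',\cdot)$, and that they first differ at the index $k$. Then everywhere on $J$ the derivative of $F(\cdot,\omega)-F(\cdot,\omega')$ has modulus at least $\vartheta_k/(10b)$, and it has the sign of $(\omega_k-\omega'_k)\re\nu_k$.
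\item There is $K$, depending only on $\tau$, $\eps$, $b$ and the length of $J$, such that $F$ has a $K$-crossing in $J$.
\item There is a constant $C_1$ with the following property. Suppose that $\tilde F=F+\mu_\omega(\psi^\beta)$ with $\norm{\psi^\beta}\le\delta'$ on $J$, where $\delta'>0$, and put $r=C_1b\delta'$. If $\beta$ is a $K$-crossing of $F$ and $[\beta-r,\beta+r]\subset J$, then $\tilde F$ has a $K$-crossing in $[\beta-r,\beta+r]$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $l$ be any index with $\omega_l\ne\omega'_l$. By minimality, one of $\Delta_lF(\beta,\omega)$ and $\Delta_l\tilde F(\beta',\omega')$ is non-negative and the other is non-positive. So \eqref{eq:Delta} gives $|\re(\nu_l\zeta(b))|\le2\eps+C\delta\le\varsigma/4$.

Write $\nu_l\zeta(b)=x+\ii x'$. Then $|x'|\ge\frac34|\zeta(b)|$ and $\re\nu_l=(x\eps b+x'\varsigma)/|\zeta(b)|^2$. Thus $|\re\nu_l|$ lies between $\varsigma/(2|\zeta(b)|)$ and $2\varsigma/|\zeta(b)|$. Since $\eps b\le|\zeta(b)|\le2\eps b$, we obtain
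\[\frac1{9b}\le\eps|\re\nu_l|\le\frac1b.\]
Pass from $\omega'$ to $\omega$ one letter at a time and use the second formula in \eqref{eq:Delta}. The index $k$ dominates, because $\sum_{l>k}\vartheta_l\le4N^{-d}\vartheta_k$ and $b\delta$ is small.

(2) Suppose that all minimisers on $J=[\beta^-,\beta^+]$ share their first $K$ letters with a fixed $\omega$. Put $Z(\beta)=\zeta(\beta)+\zeta_\omega(\varphi^\beta)$. This curve stays in the first quadrant, with $\varsigma/2\le|Z|\le b$, and
\[\operatorname{Im}(Z'\bar Z)=-\eps\varsigma+O(b\delta)\le-\eps\varsigma/2.\]
So the angle between $Z(\beta^-)$ and $Z(\beta^+)$ is at most $\pi/2$, and is bounded below in terms of $\eps$, $b$ and $|J|$. Hence there are $c>0$, depending only on these quantities, and an arc of the unit circle of length $c$, such that for $\nu$ in the arc the numbers $\re(\nu Z(\beta^\pm))$ have opposite signs and modulus at least $c$.

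The number $\nu_1^2=(-1+2\ii\sqrt2)/3$ is not an algebraic integer, so $\nu_1$ is not a root of unity. Therefore, if $K$ is large in terms of $c$, some $k\in[K/2,K)$ has $\nu_k$ in the arc. By Lemma \ref{lem:averages}, every minimiser $\omega'$ satisfies
\[\Delta_kF(\beta^\pm,\omega')=\vartheta_k\big(\re(\nu_kZ(\beta^\pm))+O(|\lambda|^{-k})\big).\]
For large $K$ it follows that the minimisers at $\beta^-$ and at $\beta^+$ differ at the index $k$, a contradiction.

(3) Suppose that all minimisers of $\tilde F$ on $[\beta-r,\beta+r]$ begin with the same word $w$ of length $K$. Some minimiser $\omega$ of $F(\beta,\cdot)$ does not begin with $w$. Let $k$ be the first index at which it differs from $w$. Let $\omega^\pm$ minimise $\tilde F(\beta\pm r,\cdot)$, and put $G^\pm=F(\cdot,\omega)-F(\cdot,\omega^\pm)$.

We have $G^\pm(\beta)\le0$, and by (1) the derivatives of $G^+$ and $G^-$ have the same sign. So for one choice of sign, $G^\pm(\beta\pm r)\le-r\vartheta_k/(10b)$. On the other hand, the minimality of $\omega^\pm$ and Lemma \ref{lem:averages}(2) give $G^\pm(\beta\pm r)\ge-C\delta'\vartheta_k$. This is impossible if $C_1>10C$.
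\end{proof}

\subsection{Islands}\label{sub:islands}
Let $L$ be a multiple of $N^{j+2}$, where $j$ is the highest level under consideration. From now on configurations are $L\Z^d$-periodic, and sites and distances are taken on the torus $(\Z/L)^d$. The constants $C$ do not depend on $L$ or $j$.

A word whose free energy is too high will be treated as a source of defects. Suppose that for $1\le i\le j$ we are given a set $\BB_i$ of \emph{banned} words of length $i$, and that no banned word is a prefix of another. A word or sequence is \emph{$j$-admissible} if it has no prefix in $\BB_1\cup\dots\cup\BB_j$.

A \emph{flag of level $i$} is a supertile whose word is in $\BB_i$, whose top tile has position divisible by $m^2$, and which has no defect within distance $2m^2N^i$. Its \emph{territory} is the cube of side $m^2N^i$ with the same lowest corner. By Lemma \ref{lem:recog}, the territory consists of good supertiles of level $i$ with the same word and with consecutive positions. Distinct flags have disjoint territories. For equal levels this follows from the positions, and for different levels from the condition on prefixes.

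The \emph{row} of a flag of level $i$ consists of the first $2^i$ sites in direction $\ee_1$, starting at its lowest corner. Let $D_j(y)$ be the union of $D(y)$ and the rows of all flags of level at most $j$. Whether $z\in D_j(y)$ depends only on $y|_{B(z,3m^2N^j)}$.

A \emph{$j$-island} of $y$ is a non-empty set $I\subset D_j(y)$, of diameter at most $4N^j$, whose distance from $D_j(y)\setminus I$ exceeds $30m^2N^j$. Distinct $j$-islands are more than $30m^2N^j$ apart. The \emph{anchor} of $I$ is its lexicographically first point, computed in any ball of radius $4N^j$ that contains it. To \emph{fill} $I$ is to apply Lemma \ref{lem:fill} at its anchor. Let $Y_j$ be the set of configurations that have no $i$-island for any $i<j$.

\begin{lem}\label{lem:islands}
The following hold.
\begin{enumerate}
\item Let $y'$ be obtained from $y\in Y_j$ by filling a $j$-island $I$ with anchor $z$. Then $B(z,20m^2N^j)$ is covered by good supertiles of $y'$ of level $j$, with a common $j$-admissible word. Moreover $D_i(y')=D_i(y)\setminus I$ for all $i\le j$. Hence $y'\in Y_j$, and its $j$-islands are those of $y$ other than $I$.
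\item If $y\in Y_j$, $x\in D_j(y)$ and $i\le j$, then $|D_j(y)\cap B(x,N^i)|\ge2^i$.
\item Let $\Lambda$ be a union of $q$ cubes of the standard grid of side $N^j$. The configurations $y\in Y_j$ with at most $s$ points of $D_j(y)$ within distance $5N^j$ of $\Lambda$ have at most $e^{Cs+C(j+1)q}$ different restrictions to $\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The configuration $y'$ has no defect in $B(z,30m^2N^j)$, which gives the covering and the common word. Suppose that this word had a banned prefix. Then $y'$ would have a flag at distance between $8m^2N^j$ and $12m^2N^j$ from $z$. It would be a flag of $y$ as well, which contradicts the isolation of $I$. So $D_j(y')$ misses $B(z,20m^2N^j)$. Outside this ball the sets $D_i$ are unchanged. The last assertions follow, since $I$ is too far from the rest of $D_j(y)$ to affect which sets are islands.

(2) The bound is clear for points in rows of level at least $i$. So it suffices to prove, by induction on $i\le j$, that $|D_i(y)\cap B(x,N^i)|\ge2^i$ for all $x\in D_i(y)$. In passing from $i$ to $i+1$ we may assume that $x\in D_i(y)$. The set $D_i(y)\cap B(x,2N^i)$ is not an $i$-island. So some $x'\in D_i(y)$ satisfies $2N^i<|x-x'|\le(2+30m^2)N^i$. The balls of radius $N^i$ about $x$ and $x'$ are disjoint and lie in $B(x,N^{i+1})$.

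(3) Call a standard grid cube of side $N^\ell$ \emph{dirty} if there is a defect within distance $4N^\ell$ of it. By (2), for $\ell\le j$ there are at most $Cs2^{-\ell}$ dirty cubes of this size in $\Lambda$. By Lemma \ref{lem:recog}, the patch on a cube that is not dirty is determined by a word, an offset and $3^d$ tiles. It can therefore be recorded in $C(\ell+1)$ bits.

Start with the $q$ given cubes. For each cube, record whether it is dirty. Subdivide it if it is dirty and $\ell>0$, and record its patch otherwise. This describes $y|_\Lambda$ in at most $C(j+1)q+Cs\sum_\ell(\ell+1)2^{-\ell}$ bits.
\end{proof}

Let $u$ be a function with $\norm u\le2\eps b$. Put
\[U=\beta Sh+Su,\qquad F_{\min}=\min_\omega\mu_\omega(u),\qquad\Theta_i=b\,2^im^{-2d}N^{-id}.\]
We say that $\BB_1,\dots,\BB_j$ are \emph{adapted} to $u$ if
\begin{equation}\label{eq:adapted}
\begin{aligned}
\mu_\omega(u)-F_{\min}&\ge\Theta_i&&\text{when $\omega$ has a prefix in $\BB_i$, $i\le j$},\\
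\mu_\omega(u)-F_{\min}&\le5\Theta_j&&\text{when $\omega$ is $j$-admissible}.
\end{aligned}
\end{equation}
The next lemma uses the inequality $|\lambda|<2$: differences of tile counts grow more slowly than the number of defects.

\begin{lem}\label{lem:energy}
Suppose that $\BB_1,\dots,\BB_j$ are adapted to $u$, and let $y\in Y_j$. Then
\begin{equation}\label{eq:global}
U(y)\ge L^d(F_{\min}-Cb\vartheta_j)+\tfrac b2|D_j(y)|.
\end{equation}
If $y'$ is obtained from $y$ by filling a $j$-island $I$, then
\begin{equation}\label{eq:local}
U(y)-U(y')\ge\tfrac b2|I|.
\end{equation}
\end{lem}

\begin{proof}
Partition the torus into \emph{pieces}, the maximal good supertiles of $y$ of level at most $j$. A piece of level $\ell<j$ has a defect within distance $4N^{\ell+1}$. By Lemma \ref{lem:islands}(2) there are at most $C|D_j(y)|2^{-\ell}$ such pieces.

Apply Lemma \ref{lem:averages}(1) to every piece. Since $|\lambda|<2$, the errors from the levels below $j$ add up to at most $C\eps b|D_j(y)|$. Those from level $j$ add up to at most $CbL^d\vartheta_j$. The main terms contribute at least $F_{\min}$ per site. By \eqref{eq:adapted}, they contribute at least $\Theta_i$ more per site in the territory of a flag of level $i$. This surplus equals $b$ for each site of the row of the flag. Finally $\beta Sh(y)\ge b|D(y)|$. This proves \eqref{eq:global}.

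For \eqref{eq:local}, let $z$ be the anchor of $I$. Let $\Lambda$ be the union of the supertiles of $y'$ of level $j$ that meet $B(z,3mN^j)$. There are at most $(7m)^d$ of them. The next layer of supertiles around $\Lambda$ is good in $y$ as well, and its word is $j$-admissible. Hence $\Lambda$ is a union of pieces of $y$, and it contains the territories of the flags whose rows meet $I$.

We have $|I|\ge2^j\ge|\lambda|^j$. The argument above, applied in $\Lambda$, gives
\[\beta Sh(y)-\beta Sh(y')+\sum_{x\in\Lambda}u(T^xy)\ge|\Lambda|F_{\min}+b|I|-C\eps b|I|.\]
By Lemma \ref{lem:averages}(1) and \eqref{eq:adapted},
\[\sum_{x\in\Lambda}u(T^xy')\le|\Lambda|F_{\min}+5(7/m)^db\,2^j+C\eps b|\lambda|^j\le|\Lambda|F_{\min}+\tfrac b4|I|.\]
For $x\notin\Lambda$, the configurations $y$ and $y'$ agree on $B(x,|x-z|/4)$. So these sites change $Su$ by at most $C\norm u$ in total. Since $\eps$ is small, \eqref{eq:local} follows.
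\end{proof}

\subsection{Summing over islands}\label{sub:sum}
Let $\Pi_j:Y_j\to Y_{j+1}$ be the map that fills all $j$-islands. By Lemma \ref{lem:islands}(1) it is well defined, and it commutes with translations. Put $\varphi_0^\beta=0$ and
\[W_0^\beta=e^{-\beta Sh-S(u^\beta+\varphi_0^\beta)},\qquad W_{j+1}^\beta(\xi)=\sum_{y\in\Pi_j^{-1}(\xi)}W_j^\beta(y).\]
By \eqref{eq:model}, $\sum_{\xi\in Y_j}W_j^\beta(\xi)=e^{L^dP_L(\beta)}$. Each $W_j^\beta(\xi)$ is a sum of exponentials of affine functions of $\beta$, so its logarithm is convex in $\beta$.

Put $\delta_i=e^{-b2^i/20}$. A $C^1$ family $\varphi^\beta$ is \emph{$i$-small} if both $f=\varphi^\beta$ and $f=\partial_\beta\varphi^\beta$ satisfy
\[\sup|f|\le\delta_i,\qquad\var_rf\le\delta_ie^{-r/N^i}\quad(r\ge0).\]
This implies $\norm f\le CN^{id}\delta_i$. We shall construct $i$-small families $\varphi_i^\beta$ such that
\begin{equation}\label{eq:effective}
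W_j^\beta=e^{-\beta Sh-Su_j^\beta}\ \text{ on }Y_j,\qquad\text{where }u_j^\beta=u^\beta+\varphi_0^\beta+\dots+\varphi_j^\beta.
\end{equation}
For large $b$ it then follows that $\|u_j^\beta\|\le2\eps b$, and that $F_j(\beta,\omega)=\mu_\omega(u_j^\beta)$ is a free energy.

\begin{prop}\label{prop:step}
Let $J\subset[b,b+2]$ be an interval. Suppose that for all $\beta\in J$ the identity \eqref{eq:effective} holds with $i$-small families $\varphi_i^\beta$, and that $\BB_1,\dots,\BB_j$ are adapted to $u_j^\beta$. Then there is a $(j+1)$-small family $\varphi^\beta_{j+1}$ on $J$ for which \eqref{eq:effective} holds at level $j+1$.
\end{prop}

\begin{proof}
Put $\rho=2mN^j$, $R=N^{j+1}$, $a=e^{-b2^j/4}$ and $U=\beta Sh+Su_j^\beta$. For $y\in Y_j$, let $\eta_z$ be the patch $y|_{B(z,\rho)}$ if $z$ anchors a $j$-island, and let $\eta_z=\varnothing$ otherwise. Then $y$ is determined by $\eta$ and $\Pi_jy$.

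For $\xi\in Y_{j+1}$ and $0<\alpha\le1$, let $\mathbb P_{\alpha,\xi}$ be the probability measure on $\Pi_j^{-1}(\xi)$ proportional to $\alpha^{n(y)}e^{-U(y)}$, where $n(y)$ is the number of $j$-islands.

\emph{Step 1: one island.} Let $y\in Y_j$ have $\eta_z=\varnothing$. Call a patch $\gamma$ on $B(z,\rho)$ \emph{insertable} if writing it into $y$ gives a configuration $y^\gamma\in Y_j$ that has a $j$-island anchored at $z$, with filling $y$. Put $w(\gamma|y)=e^{U(y)-U(y^\gamma)}$ if $\gamma$ is insertable, and $w(\gamma|y)=0$ otherwise.

By Lemma \ref{lem:islands}(1), the conditional law of $\eta_z$, given the other coordinates, has weight $1$ at $\varnothing$ and weight $\alpha w(\gamma|y)$ at $\gamma$. By Lemma \ref{lem:islands}(2) and (3), an island has $s\ge2^j$ points, and at most $e^{Cs}$ insertable patches produce an island of size $s$. So \eqref{eq:local} gives
\begin{equation}\label{eq:activity}
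\sum_\gamma w(\gamma|y)\le\sum_{s\ge2^j}e^{(C-b/2)s}\le a.
\end{equation}

Let $y'$ be a second such configuration, equal to $y$ on $B(z,r)$, where $r\ge R$. Insertability depends only on $B(z,R)$, so the same patches are insertable in both, and they change $Sh$ by the same amounts. The site $x$ contributes to $U(y^\gamma)-U(y)-U(y'^\gamma)+U(y')$ at most $2\var_su_j^\beta\le2e^{-s/N^j}$, where
\[s=\max(r-|x-z|,\ |x-z|-\rho-1)\ge r/6+|x-z|/3.\]
These contributions sum to at most $CR^de^{-4r/R}$. Together with \eqref{eq:activity}, this gives, for any two such configurations,
\begin{equation}\label{eq:influence}
\sum_\gamma|w(\gamma|y)-w(\gamma|y')|\le a'\exp\big(-4\operatorname{dist}(z,\{y\ne y'\})/R\big),\qquad a'=CR^da.
\end{equation}

\emph{Step 2: coupling.} Let $\xi,\xi'\in Y_{j+1}$, and let $\ell(z)$ be the distance from $z$ to $\{\xi\ne\xi'\}$. Consider the following Markov chain on $\Pi_j^{-1}(\xi)\times\Pi_j^{-1}(\xi')$. It picks $z$ uniformly and resamples $\eta_z,\eta'_z$ from an optimal coupling of their conditional laws.

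Each marginal chain is irreducible, since islands can be removed one at a time. So a stationary law of the chain is a coupling of $\mathbb P_{\alpha,\xi}$ and $\mathbb P_{\alpha,\xi'}$. Let $q_z$ be the probability that $\eta_z\ne\eta'_z$ under this law. By stationarity, $q_z$ is the expected total variation distance between the two conditional laws at $z$.

The two configurations can differ only on $\{\xi\ne\xi'\}$ and on the balls $B(x,\rho)$ with $\eta_x\ne\eta'_x$. Thus \eqref{eq:influence} gives
\[q_z\le\alpha a'\Big(e^{-4\ell(z)/R}+C\sum_xq_xe^{-4|x-z|/R}\Big).\]
So $q^*=\max_zq_ze^{2\ell(z)/R}$ satisfies $q^*\le\alpha a'(1+CR^dq^*)$. For large $b$ we have $CR^da'\le1/2$ for every $j$, and therefore
\begin{equation}\label{eq:coupling}
q_z\le2\alpha a'e^{-2\ell(z)/R}.
\end{equation}

\emph{Step 3: the new term.} On $Y_{j+1}$ define
\[\phi^\beta(\xi)=-\int_0^1\mathbb P_{\alpha,\xi}(\eta_0\ne\varnothing)\,\frac{d\alpha}\alpha,\qquad
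\psi^\beta(\xi)=\mathbb E_{1,\xi}\,f(y)-f(\xi),\]
where $f=h+\partial_\beta u_j^\beta$. Differentiate the logarithm of the normalising constant of $\mathbb P_{\alpha,\xi}$ in $\alpha$, and then in $\beta$ at $\alpha=1$. By translation covariance this gives
\begin{equation}\label{eq:new}
W_{j+1}^\beta(\xi)=e^{-U(\xi)-S\phi^\beta(\xi)},\qquad\partial_\beta S\phi^\beta(\xi)=S\psi^\beta(\xi).
\end{equation}
By \eqref{eq:activity} and \eqref{eq:coupling}, $|\phi^\beta|\le a$ and $\var_r\phi^\beta\le2a'e^{-2r/R}$ on $Y_{j+1}$.

The function $f$ satisfies $|f(y)-f(y')|\le C\exp(-4\operatorname{dist}(0,\{y\ne y'\})/R)$. Hence \eqref{eq:activity} gives $|\psi^\beta|\le CR^da$, and \eqref{eq:coupling} gives $\var_r\psi^\beta\le Ce^{-2r/R}$. The geometric mean of these two bounds yields $\var_r\psi^\beta\le C(R^da)^{1/2}e^{-r/R}$.

Fix $\beta'\in J$ and put $\varphi_{j+1}^\beta=\phi^{\beta'}+\int_{\beta'}^\beta\psi^s\,ds$. By \eqref{eq:new}, the identity \eqref{eq:effective} holds at level $j+1$. Since $a^{1/2}=e^{-b2^j/8}$ and $\delta_{j+1}=e^{-b2^j/10}$, the bounds required for $(j+1)$-smallness hold on $Y_{j+1}$ when $b$ is large, uniformly in $j$.

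It remains to extend $\varphi^\beta_{j+1}$ to $\tau^{\Z^d}$. Send each configuration to an element of the finite set $Y_{j+1}$ that agrees with it on the largest ball about $0$, breaking ties by a fixed order. This map preserves agreement on every ball $B(0,r)$, so composing with it preserves the bounds.
\end{proof}

\subsection{Nested intervals}
We now choose the banned words and the temperature together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $r_j=2^jN^{-jd}$ and fix $j_0$. We shall find a first-order transition within distance $r_{j_0}$ of $b+1$. Let $K$ be given by Lemma \ref{lem:crossings}(2) for intervals of length $r_{j_0}$, and put $c_0=\vartheta_K/(10b)$. Fix $n>j_0$ and a multiple $L$ of $N^{n+2}$. Note that $K$ and $c_0$ do not depend on $n$ or $L$.

\emph{The induction.} For $j\le n$ we construct nested intervals $J_j=[\beta_j-r_j,\beta_j+r_j]$, sets $\BB_j$ and families $\varphi_j^\beta$, so that the hypotheses of Proposition \ref{prop:step} hold on $J_j$. We also require that $\beta_j=b+1$ for $j\le j_0$, and that $\beta_j$ is a $K$-crossing of $F_j$ for $j>j_0$. For $j=0$ nothing is banned, and \eqref{eq:adapted} holds because $\eps$ is small.

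Given stage $j<n$, Proposition \ref{prop:step} provides $\varphi_{j+1}^\beta$, and hence $F_{j+1}$, on $J_j$. We choose $\beta_{j+1}$ within distance $r_j/2$ of $\beta_j$, which ensures $J_{j+1}\subset J_j$. For $j<j_0$ we take $\beta_{j+1}=\beta_j$. For $j=j_0$ we use Lemma \ref{lem:crossings}(2). For $j>j_0$ we use Lemma \ref{lem:crossings}(3), which applies because $CbN^{(j+1)d}\delta_{j+1}\le r_j/2$ for all $j$ when $b$ is large.

Write $E_i(\beta,\omega)=F_i(\beta,\omega)-\min F_i(\beta,\cdot)$. Let $\BB_{j+1}$ consist of the $j$-admissible words $w$ of length $j+1$ with
\[E_{j+1}(\beta_{j+1},w00\cdots)\ge3\Theta_{j+1}.\]
To check \eqref{eq:adapted}, let $1\le i\le j+1$ and $\beta\in J_{j+1}$, and let $w$ be the prefix of $\omega$ of length $i$. We estimate separately the effect of changing the tail of $\omega$, of changing $\beta$, and of the terms $\varphi_l$ with $l>i$. By Lemma \ref{lem:averages},
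\[|E_{j+1}(\beta,\omega)-E_i(\beta_i,w00\cdots)|\le C\eps b\vartheta_i+Cr_i+C\sum_{l>i}N^{ld}\delta_l\le2\Theta_i.\]
This gives both parts of \eqref{eq:adapted} and completes the induction.

\emph{The pressure on $J_n$.} Sum \eqref{eq:effective} over $Y_n$, using \eqref{eq:global} and Lemma \ref{lem:islands}(3) with $\Lambda$ the whole torus. Since $(n+1)N^{-nd}\le C\vartheta_n$, we obtain
\begin{equation}\label{eq:upper}
P_L(\beta)\le-\min_\omega F_n(\beta,\omega)+Cb\vartheta_n\qquad(\beta\in J_n).
\end{equation}

For a lower bound, let $\omega$ be $n$-admissible. Cut a cube of side $L$ out of a large supertile whose word is a prefix of $\omega$, and repeat it periodically. Apply $\Pi_{n-1}\cdots\Pi_0$ to obtain $\xi_\omega\in Y_n$. All defects, flags and fillings lie within a distance of the seams that depends on $n$ but not on $L$. So as $L\to\infty$, the proportion of sites that lie in good supertiles of $\xi_\omega$ with word $\omega_0\dots\omega_{n-1}$ tends to $1$.

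Put $Q_\omega(\beta)=L^{-d}\log W_n^\beta(\xi_\omega)$. This is a convex function, and $Q_\omega\le P_L$. If $L$ is large in terms of $n$, then Lemma \ref{lem:averages}(1) gives
\begin{equation}\label{eq:lower}
Q_\omega(\beta)=-F_n(\beta,\omega)+O(b\vartheta_n)\qquad(\beta\in J_n).
\end{equation}

\emph{The corner.} Let $\omega,\omega'$ be minimisers of $F_n(\beta_n,\cdot)$ that differ among their first $K$ letters. By \eqref{eq:adapted} they are $n$-admissible. By Lemma \ref{lem:crossings}(1), after exchanging them if necessary,
\[F_n(\beta_n-r_n,\omega')\le F_n(\beta_n-r_n,\omega)-c_0r_n.\]
Using \eqref{eq:lower}, then the convexity of $Q_\omega$, and finally \eqref{eq:upper}, we get
\begin{align*}
P_L(\beta_n+r_n)+P_L(\beta_n-r_n)&\ge Q_\omega(\beta_n+r_n)+Q_{\omega'}(\beta_n-r_n)\\
&\ge Q_\omega(\beta_n+r_n)+Q_\omega(\beta_n-r_n)+c_0r_n-Cb\vartheta_n\\
&\ge2Q_\omega(\beta_n)+c_0r_n-Cb\vartheta_n\\
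&\ge2P_L(\beta_n)+c_0r_n-Cb\vartheta_n.
\end{align*}
Now $\vartheta_n/r_n\le(\sqrt3/2)^n$, and $P_L\to P$ uniformly on $[b,b+2]$. So for every large $n$, taking $L$ large enough produces a point $\hat\beta_n$, within distance $r_{j_0}$ of $b+1$, such that
\[P(\hat\beta_n+r_n)+P(\hat\beta_n-r_n)-2P(\hat\beta_n)\ge\tfrac12c_0r_n.\]

Let $\hat\beta$ be a limit point of the sequence $(\hat\beta_n)$. Since $r_n\to0$, the slope of the convex function $P$ increases by at least $c_0/2$ across every neighbourhood of $\hat\beta$. Hence $P'(\hat\beta+)-P'(\hat\beta-)\ge c_0/2$, and there is a first-order transition at $\hat\beta$. As $j_0$ was arbitrary and $b$ was any sufficiently large number, the theorem follows.
\end{proof}

\end{document}
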